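\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{{\bf E}}
\newcommand{\prob}{{\bf P}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Following the trail of a random walker in a random scenery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A random walker on a group changes the law of the i.i.d.\ labels along its path. If the change can be detected, can the path be found? We show that the two problems have the same threshold, for every transient walk with finitely supported steps on every finitely generated group. Below the threshold, the perturbed and unperturbed sceneries have equivalent laws. Above it, one can compute from the scenery a path that shares a positive fraction of its vertices with the trail. For simple random walk on $\Z^d$ the threshold is zero. We also show that the infimum of the relative entropies at which a trail can be detected is the Avez entropy divided by the escape probability.
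\end{abstract}

\maketitle

\section{Introduction}

Let $X=(X_0,X_1,\dots)$ be a transient random walk on a group $G$, started at the identity $e$. We assume that the step distribution has a finite support which generates $G$ as a group, and we view $G$ as the corresponding Cayley graph. The steps need not be symmetric. Write $[X]$ for the {\bf trail}, the set of vertices visited by $X$.

Let $\mu\neq\nu$ be probability measures of full support on a finite set $\Omega$, and put
\[
\nu_t=(1-t)\mu+t\nu,\qquad 0<t\le1 .
\]
Let $P=\mu^G$. Let $Q_t$ be the law of a scenery whose labels are independent given $X$, with law $\nu_t$ on $[X]$ and law $\mu$ elsewhere. We call $t$ the {\bf level}.

Berger and Peres \cite[Proposition 1.1]{BP} proved that $P$ and $Q_t$ are either singular or mutually absolutely continuous. In the second case they are called {\bf indistinguishable}. They showed that singularity always holds for simple random walk on $\Z^d$. They also showed that it can fail for walks with a drift when $d\ge4$, and for simple random walks of positive speed.

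A test for singularity may say very little about where the trail is. For simple random walk, the test in \cite{BP} looks for rare small cubes that the walk has nearly filled. We therefore consider the {\bf reconstruction problem}: {\it given only the scenery, can one find a positive fraction of the trail?}

\begin{definition}
The trail {\bf can be followed} at level $t$ if there are $c>0$ and paths $\hat\gamma_n$ from $e$, with at most $n$ steps and determined by the labels within distance $n$ of $e$, such that
\[
\prob\bigl(|[\hat\gamma_n]\cap[X]|\ge cn\bigr)\longrightarrow1 .
\]
\end{definition}

\subsection{General groups}
Our main result is that there is no intermediate phase in which the trail can be detected but not followed.

\begin{theorem}\label{thm:main}
For every $G$, $X$, $\mu$ and $\nu$ as above, there is $t_c\in[0,1]$ with the following properties.
\begin{enumerate}
\item If $t<t_c$, then $P$ and $Q_t$ are indistinguishable, and the trail cannot be followed.
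\item If $t>t_c$, then the trail can be followed. Moreover, there are $c>0$ and events $\mathcal E_n$, determined by the labels within distance $n$ of $e$, with $P(\mathcal E_n)\le e^{-cn}$ and $Q_t(\mathcal E_n)\to1$.
\end{enumerate}
\end{theorem}

The theorem does not say what happens at $t=t_c$.

\subsection{Groups of polynomial growth}
In the cases where \cite{BP} proved that every perturbation of $\Z^d$ by a random walk is detectable, the trail can in fact be followed.

\begin{theorem}\label{thm:poly}
Let $G$ have polynomial growth of degree $d$. If the walk has zero speed, or if $d\le3$, then $t_c=0$ for all $\mu\neq\nu$.
\end{theorem}

\subsection{A relative entropy criterion}
For rays in a tree, the criterion of \cite{BP} compares $H(\nu|\mu)=\sum\nu\log(\nu/\mu)$ with the dimension of the law of the ray. Its counterpart for random walks involves the Avez entropy $h=\lim H(X_n)/n$ and the escape probability $\rho=\lim|\{X_0,\dots,X_n\}|/n$.

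\begin{theorem}\label{thm:ent}
\begin{enumerate}
\item If $H(\nu|\mu)<h/\rho$, then $P$ and $Q_1$ are indistinguishable.
\item For every $u>h/\rho$ there are $\mu,\nu$ with $H(\nu|\mu)\le u$ for which $P$ and $Q_1$ are singular.
\end{enumerate}
\end{theorem}

A symmetric walk has $h>0$ exactly when it has positive speed \cite[Chapter 14]{LP}. Thus the positive speed hypothesis of \cite{BP} is necessary and sufficient for all perturbations of small relative entropy to be undetectable.

\subsection{Structure of the paper}
Section \ref{sec:tools} reduces Theorem \ref{thm:main} to a finite-size criterion. Section \ref{sec:super} treats groups of superpolynomial growth. Section \ref{sec:poly} treats polynomial growth and proves Theorem \ref{thm:poly}. Theorem \ref{thm:ent} is proved in Section \ref{sec:ent}.

\medskip\noindent{\bf Remark.}
The closest earlier work is on directed polymers. For a directed walk $(n,S_n)$ in $\Z^{1+d}$, the likelihood ratio is the normalized partition function, $Q_t$ is its size-biased law \cite{Bi}, and singularity is strong disorder. Junk and Lacoin \cite{JL1,JL2} proved the long-standing conjecture that the critical points for strong and very strong disorder coincide there. They allow more general labels than we do, and for simple random walk they also settle the critical case. The two critical points can differ on non-transitive graphs \cite{CSZ} and for very heavy-tailed steps \cite{Vi}. Finite versions of the detection problem were studied in \cite{ACHZ}.

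The proofs in \cite{JL1,JL2} use that the partition function is a martingale in time and that $\Z^d$ has polynomial growth. Here the walk can return to any region at any time, so there is no such martingale, and the growth is arbitrary.

We use several known ideas. Lemma \ref{lem:split} is a discrete form of Kahane's convexity inequality \cite{Ka}, and Lemma \ref{lem:comp} is proved in the manner of reverse hypercontractivity \cite{MOS}. The filled balls in Section \ref{sec:poly} come from \cite{BP}. Waiting for rare favourable regions follows \cite{JL1}, and the use of fractional moments over clusters follows \cite{DGLT}.

\section{Comparing and combining tests}\label{sec:tools}

Making the walk lazy changes neither its trail nor $h/\rho$, so we assume that it is lazy. Let $\Psi$ be its law, $p_n$ the law of $X_n$, $p_n^*=\max p_n$, and $\Gamma=\sum_np_n$. Balls are written $B(x,R)$, with $B(R)=B(e,R)$ and $V(R)=|B(R)|$. The set $\{X_i,\dots,X_j\}$ is written $X[i,j]$. Constants $c,C$ may depend on the walk, on $\mu,\nu$ and on the levels considered.

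Write $\nu_t/\mu=r_t=1+t\xi$, and $r_t(S)=\prod_{v\in S}r_t(\omega_v)$ for finite $S$. Put $b=\log(\max r_1/\min r_1)$. To {\bf plant} a set $D$ at level $t$ is to give its labels the law $\nu_t$, the others having law $\mu$. Expectation over such a scenery is $\E_{t,D}$.

For finite $\Lambda\ni e$, let
\[
g_\Lambda=\int r_t([\gamma]\cap\Lambda)\,d\Psi(\gamma),\qquad g_n=\int r_t(\gamma[0,n])\,d\Psi(\gamma).
\]
The first is the density of $Q_t$ on $\Lambda$, so $Q_t\ll P$ whenever the family $(g_\Lambda)$ is tight under $Q_t$. The second is the density of the law $Q_t^{(n)}$ obtained by planting only $X[0,n]$. Planting a larger set stochastically increases the variables $\xi(\omega_v)$.

We will also use the standard consequence of the Nash inequality for lazy walks,
\begin{equation}\label{eq:nash}
p_n^*\le 2/V(R)+e^{-cn/R^2}\qquad(n,R\ge1).
\end{equation}
Indeed, laziness gives $\|f\|_2^2-\|f*p_1\|_2^2\ge c\max_{|x|=1}\|f-f(\cdot\,x)\|_2^2$. For a probability vector $f$, averaging over $B(R)$ bounds the right side below by $c(\|f\|_2^2-2/V(R))/R^2$. Now iterate and use $p_{2n}^*\le\|p_n\|_2^2$.

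\subsection{Two comparison inequalities}
Let $m$ be a finite measure, and let the sets $S_\gamma$ lie in a fixed finite set. A {\bf splitting off $D$} of $Y=\int r_a(S_\gamma)\,dm(\gamma)$ is obtained as follows. For each $\gamma$ and each $v\in S_\gamma\setminus D$, replace the factor $r_a(\omega_v)$ by $1$ or by some $r_a(\omega^j_v)$. The choice may depend on $\gamma$ and $v$, and the $\omega^j_v$ are independent with law $\mu$.

\begin{lemma}\label{lem:split}
If the labels off $D$ are i.i.d.\ with law $\mu$, and $\tilde Y$ is a splitting of $Y$ off $D$, then $\E\psi(Y)\le\E\psi(\tilde Y)$ for concave $\psi$, whatever the labels on $D$.
\end{lemma}

\begin{proof}
Treat one vertex $v$ at a time, with all other labels fixed. The two variables then have the form $y+(y_0+\sum_jy_j)r_a(\omega_v)$ and $y+y_0+\sum_jy_jr_a(\omega_v^j)$, with nonnegative coefficients. The second is a convex combination of copies of the first and of its mean. Apply Jensen's inequality.
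\end{proof}

The next lemma describes what is gained by raising the level.

\begin{lemma}\label{lem:comp}
For $0<t<t'\le1$ there are $a\in(0,t)$ and $s,\theta\in(0,1)$ with the following property. Let $Y=\int r_t(S_\gamma)\,dm$, let $\beta=\beta(\gamma)\ge1$, and let $\tilde Y$ be a splitting off $D$ of $\int\beta^{-1}r_a(S_\gamma)\,dm$. Then
\[
\frac1s\log\E_{t,D}Y^s\le(1-\theta)\,\E_{t',D}\log\tilde Y+\theta\log\int\beta^{1/\theta}e^{-|S_\gamma\cap D|}\,dm .
\]
\end{lemma}

\begin{proof}
We first choose $a$, $s$ and $\delta\in(0,1)$ so that for all $y\in[0,1]$,
\begin{align}
\tfrac1s\log\E_\mu(1+yt\xi)^s&\le\E_\mu\log(1+ya\xi),\label{eq:off}\\
\tfrac1s\log\E_{\nu_t}(1+yt\xi)^s&\le\E_{\nu_{t'}}\log(1-y+ye^{-\delta}r_a).\label{eq:on}
\end{align}
By Hoeffding's lemma, each left side exceeds the corresponding mean of $\log(1+yt\xi)$ by at most $Csy^2$. Passing from $\nu_t$ to $\nu_{t'}$ raises this mean by $(t'-t)\E_\mu[\xi\log(1+yt\xi)]\ge cy$. Replacing $r_t$ by $e^{-\delta}r_a$ lowers it by at most $Cy(t-a+\delta)$. So \eqref{eq:on} holds when $t-a$, $\delta$ and $s$ are small. The function $x\mapsto\E_\mu\log(1+x\xi)$ is uniformly concave on $[0,1]$, with derivative $0$ at $0$. So \eqref{eq:off} holds after decreasing $s$.

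The variable $Y$ is affine in each $r_t(\omega_v)$, with nonnegative coefficients. Apply \eqref{eq:on} on $D$ and \eqref{eq:off} off $D$, one vertex at a time. After each step, move the geometric mean over that vertex outside the $L^s$ norm over the remaining ones. This is allowed because, by H\"older's inequality, the norm of a geometric mean is at most the geometric mean of the norms. We obtain
\[
\frac1s\log\E_{t,D}Y^s\le\E_{t',D}\log\int e^{-\delta|S_\gamma\cap D|}r_a(S_\gamma)\,dm .
\]
With $\theta=\delta/(b+1)$, the last integral is at most
\[
\Bigl(\int\beta^{-1}r_a(S_\gamma)\,dm\Bigr)^{1-\theta}\Bigl(\int\beta^{1/\theta}e^{-(b+1)|S_\gamma\cap D|}r_a(S_\gamma)\,dm\Bigr)^{\theta}.
\]
Use Lemma \ref{lem:split} for the first factor. For the second, use Jensen's inequality and $\E_{t',D}r_a(S)\le e^{b|S\cap D|}$.
\end{proof}

\subsection{A finite-size criterion}

\begin{definition}
A {\bf probe} at level $t$ consists of a bounded stopping time $\sigma\ge1$, a set $A\subset X[0,\sigma]$ determined by $X_0,\dots,X_\sigma$, and functions $\phi_x$, $x\in G$. Each $\phi_x$ is a finite nonnegative combination of products $r_a(S)$ with $0\le a\le1$, and we require
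\begin{equation}\label{eq:probe}
\sum_x\E_P\phi_x\le1,\qquad \E\bigl[\E_{t,A}\log\phi_{X_\sigma}\bigr]>b\,\E\bigl|A\cap X[\sigma,\infty)\bigr| .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:probe}
If there is a probe at level $t$, then the conclusions of Part (2) of Theorem \ref{thm:main} hold at level $t$.
\end{proposition}

\begin{proof}
Let $\sigma\le L$ and $k=\lfloor n/L\rfloor$. Restarting the probe gives times $\sigma_1<\dots<\sigma_k\le n$ and sets $A_1,\dots,A_k$. The sets $A_i'=A_i\setminus X[\sigma_i,\infty)$ are disjoint. Take $k$ separate sceneries, and plant $A_i'$ in $\omega^i$. Their joint density $\tilde g$ with respect to $P^k$ is a splitting of $g_n$.

Let $\phi^i_{y,x}$ be $\phi_{y^{-1}x}$, evaluated on $\omega^i$ as seen from $y$. With $x_0=e$, put
\[
\Phi=\sum_{x_1,\dots,x_k}\prod_{i=1}^k\phi^i_{x_{i-1},x_i}.
\]
Its mean under $P^k$ is at most $1$. Under the planted law, keep only the term $x_i=X_{\sigma_i}$. Changing one label changes $\log\phi_x$ by at most $b$. Hence
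\[
\log\Phi\ge\sum_i\bigl(U_i-b|A_i\setminus A_i'|\bigr),
\]
where the $U_i$ are i.i.d.\ copies of $\log\phi_{X_\sigma}$ with all of $A$ planted. The summands are stationary and ergodic, with positive mean by \eqref{eq:probe}. So for some $c>0$ and $u=e^{cn}$, we have $\Phi\ge u^2$ with probability tending to $1$. By Lemma \ref{lem:split},
\[
Q_t(g_n\le u)\le Q_t^{(n)}(g_n\le u)\le\E_P\min(g_n,u)\le\E_{P^k}\min(\tilde g,u)\le u\cdot u^{-2}+o(1).
\]
Thus we may take $\mathcal E_n=\{g_n>e^{cn}\}$.

Now sample $\hat\gamma_n$ with probability proportional to its contribution to $g_n$. The paths with fewer than $\eps n$ vertices on $[X]$ make a contribution whose mean is at most $e^{b\eps n}$. If $b\eps<c$, this is negligible compared with $g_n$, with probability tending to $1$. Fixing the randomness used in the sampling makes $\hat\gamma_n$ a function of the scenery.
\end{proof}

Most of the paper is devoted to the converse.

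\begin{proposition}\label{prop:key}
If there is no probe at level $t'$, then $Q_t\ll P$ for every $t<t'$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t_c=\inf\{t:Q_t\perp P\}$, with $\inf\emptyset=1$. Part (2) follows from Propositions \ref{prop:key} and \ref{prop:probe}. For $t<t_c$, indistinguishability follows from \cite[Proposition 1.1]{BP}.

Suppose that the trail can be followed at level $t$, and let $t'>t$. Given a scenery $\omega'$, resample each label from $\mu$ with probability $1-t/t'$, and call the result $\omega$. This turns level $t'$ into level $t$. Sum $\xi(\omega'_v)$ over the resampled vertices of $\hat\gamma_n(\omega)$. Given $X$ and $\omega$, the contributions of the vertices are bounded and independent. Under $P$ they have mean zero. Under $Q_{t'}$ they have mean zero off the trail and mean at least $c>0$ on it. Therefore $Q_{t'}\perp P$ for all $t'>t$, and $t\ge t_c$.
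\end{proof}

\section{Groups of superpolynomial growth}\label{sec:super}

In this section we prove Proposition \ref{prop:key} when $G$ is not virtually nilpotent. Fix $t<t_1<t'$, and assume that there is no probe at level $t'$.

We cut the trail into pieces, each carrying a small amount of evidence. Since there is no probe, the position of the walker becomes very costly to guess after only a few pieces. We then show that no path can extract much more from the trail than the sum of what the pieces provide.

\subsection{Typical paths}
Since $G$ is not virtually nilpotent, $V(2R)/V(R)\to\infty$ by \cite[Corollary 11.2]{BGT}. Also, $V(R)\ge R^{c(\log\log R)^c}$ for large $R$ by \cite[Corollary 1.10]{ST}. Taking a radius of order $n^{1/3}$ in \eqref{eq:nash} gives $p_n^*\le C/V(cn^{1/3})$. Hence for every $A$, and all $z$ and $R\ge1$,
\begin{equation}\label{eq:ball}
\prob(X_n\in B(z,R))\le C_A(R^3/n)^A ,
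\end{equation}
and $-\log p_n^*\ge c\log n\,(\log\log n)^c$ for large $n$.

Define the {\bf cost} of a time interval by $\kappa(i,j)=-\log p_{j-i}(X_i^{-1}X_j)$. We work at a large scale
\[
\ell=2^k,\qquad\lambda=\ell/k^{\alpha},\qquad N=\lceil e^\lambda\rceil .
\]
Here $\alpha>0$ is fixed and so small that $\kappa(0,n)\ge\ell$ for all $n\ge N$. An event is {\bf rare} if its probability is bounded by a summable function of $k$, uniformly in $\Lambda$.

\begin{lemma}\label{lem:typ}
Outside an event of probability $C/N$, for all $i\le j\le n\le N$ and $u\ge1$,
\begin{gather}
\kappa(i,j)\le\kappa(0,n)+5\lambda,\qquad\Gamma(X_n)\le e^{-\kappa(0,n)+6\lambda},\label{eq:mono}\\
|X[0,N]\cap B(X_i,u)|\le C\lambda u^3 .\label{eq:occ}
\end{gather}
\end{lemma}

\begin{proof}
Condition on the increments outside $[i,j]$ and sum over the value of $X_i^{-1}X_j$. This gives $\E e^{\kappa(i,j)-\kappa(0,n)}\le1$. By \eqref{eq:ball}, the expected time spent in any ball of radius $u$ is at most $Cu^3$. In particular,
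\begin{equation}\label{eq:green}
\E\bigl[\Gamma(X_n)/p_n(X_n)\bigr]\le\sum_{x\in B(n)}\Gamma(x)\le Cn^3\qquad(n\ge1).
\end{equation}
Markov's inequality and a union bound give \eqref{eq:mono}. By the Markov property, the time spent in a ball of radius $u$ has an exponential tail on the scale $u^3$. The same holds for the reversed walk. Applying this on both sides of time $i$, for $u\le N$, gives \eqref{eq:occ}.
\end{proof}

\subsection{Cutting the trail into pieces}
Let $W_m(y,x)$ be the sum of $r_{t_1}(\gamma[0,m])$ over the $m$-step paths from $y$ to $x$, weighted by their probabilities. Define the {\bf score}
\[
\Sigma(i,j)=\E_{t_1,X[i,j]}\log W_{j-i}(X_i,X_j).
\]
It depends only on the increments between times $i$ and $j$. Let $K$ be a constant multiple of $\lambda$, chosen below. Put $\tau_0=0$ and
\[
\tau_j=\inf\{m>\tau_{j-1}:\Sigma(\tau_{j-1},m)\ge K\}.
\]
The $j$th {\bf piece} is the time interval $[\tau_{j-1},\tau_j)$, which may be infinite. For large $k$,
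\begin{equation}\label{eq:piece}
\Sigma(\tau_{j-1},m)<K\quad\text{for all $m$ in the $j$th piece.}
\end{equation}

\begin{lemma}\label{lem:few}
One can choose $K$, and an integer $J$ with $J\le\lambda$ and $J\lambda=o(\ell)$, so that outside a rare event, $\kappa(0,n)\le\ell/2$ implies $n<\min(N,\tau_J)$.
\end{lemma}

\begin{proof}
Let $a_1,\theta_1$ be given by Lemma \ref{lem:comp} for the levels $t_1<t'$. Let $W'_m$ be $W_m$ with $r_{a_1}$ in place of $r_{t_1}$. That lemma with $\beta=1$, and Jensen's inequality, give
\[
\Sigma(0,m)\le(1-\theta_1)\E_{t',X[0,m]}\log W'_m(e,X_m)-\theta_1\kappa(0,m).
\]
At $m=\tau_1$, the expectation on the right is therefore at least $K+\theta_1\kappa(0,\tau_1)$.

Let $\Delta=\sup_{m\le\tau_1}\kappa(0,m)$ and $f(u)=\prob(\Delta\ge u)$. For $K\le u\le\ell$, take
\[
\sigma=\tau_1\wedge\min\{m:\kappa(0,m)\ge u\}\le N,\qquad
\phi_x=\frac1{2N}\sum_{m=1}^N\bigl(W'_m(e,x)+p_m(x)\bigr),
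\]
and $A=X[0,\sigma]$. On $\{\Delta<u\}$ we have
\[
\E_{t',A}\log\phi_{X_\sigma}\ge K+\theta_1\kappa(0,\tau_1)-\log2N .
\]
On the complement the same quantity is at least $-u-C-\log2N$, since one step raises the cost by at most $C$.

By Lemma \ref{lem:typ}, $\E[\Delta-\kappa(0,\tau_1);\Delta<u]\le6\lambda$. By \eqref{eq:occ} and \eqref{eq:ball},
\[
\E|A\cap X[\sigma,\infty)|\le C+C\lambda\sum_m m^3p_m^*\le C\lambda .
\]
These data do not form a probe, so
\[
K(1-f(u))+\theta_1\E[\Delta;\Delta<u]-2uf(u)\le C_1\lambda ,
\]
where $C_1$ does not depend on $K$. Choose $K=2C_1\lambda$. Then
\[
F(u):=\frac K2+\theta_1\int_0^uf\le4uf(u)\qquad(K\le u\le\ell).
\]
Thus $F'\ge\theta_1F/(4u)$, and integration gives $f(\ell)\ge\frac18(\ell/K)^{\theta_1/4-1}$.

Let $J=\lceil(\ell/K)^{1-\theta_1/8}\rceil$, and recall that $\ell/K\asymp k^\alpha$. By the strong Markov property, except with probability $(1-f(\ell))^J\le\exp(-ck^{\alpha\theta_1/8})$, there are $j\le J$ and $m\le\tau_j$ with $\kappa(\tau_{j-1},m)\ge\ell$. If $\kappa(0,n)\le\ell/2$, then $n<N$, and \eqref{eq:mono} forces $n<m$.
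\end{proof}

Put $R=\lambda^{1/8}$. Call a time $i\le N$ in one of the first $J$ pieces {\bf crowded} if $X_i$ is within distance $R$ of a vertex visited in an earlier piece. Let $Z$ be the set of positions at crowded times.

\begin{lemma}\label{lem:crowd}
Outside a rare event, $|Z|\le J\lambda$.
\end{lemma}

\begin{proof}
Condition on the walk up to a time $\tau_j\le N$, and suppose that this portion satisfies \eqref{eq:occ}. By \eqref{eq:ball} with $A$ large, the expected number of later times spent within distance $R$ of $X[0,\tau_j]$ is at most
\[
R^4+1+\sum_{u>R^4}C\lambda u^3\,C_A(R^3/u)^A\le3\lambda^{1/2}.
\]
Sum over $j<J$ and use Markov's inequality.
\end{proof}

\subsection{Giving each piece its own scenery}
From now on, $a,s,\theta$ are given by Lemma \ref{lem:comp} for the levels $t<t_1$.

A {\bf schedule} colours the nonnegative integers with the colours $1,\dots,J$. It is specified by finitely many switching times, whose successive spacings from time $0$ are $u_1,u_2,\ldots\ge3$, and by the colour of each resulting interval. Its weight is $\beta=\prod_i(Ju_i^2)$. Since $\sum_{u\ge3}u^{-2}<1/2$, the sum of $\beta^{-1}$ over all schedules is at most $2J$.

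Given a schedule and a path $\gamma$, let $j(v)$ be the colour of the first visit of $\gamma$ to $v$. For $I\subset\{1,\dots,J\}$ and $x=(x_j)_{j\in I}$, define a function of $J$ sceneries by
\[
\Phi_x=\frac1{2J}\sum_{\text{schedules}}\beta^{-1}\int{\bf 1}\{x_j\in[\gamma]\ \forall j\in I\}\prod_{v\in[\gamma]\cap\Lambda}r_a(\omega_v^{j(v)})\,d\Psi(\gamma).
\]

\begin{lemma}\label{lem:np}
Outside a rare event, the following holds for every $I$ and all disjoint intervals $[n_j,m_j]\subset[0,N]$, $j\in I$, arranged in increasing order. Take $J$ sceneries that are independent given $X$, with $X[n_j,m_j]$ planted at level $t_1$ in $\omega^j$ for $j\in I$, and nothing else planted. Then, with $x_j=X_{m_j}$,
\[
\E[\log\Phi_x\mid X]\le\sum_{j\in I}\Sigma(n_j,m_j)+CJ\lambda .
\]
\end{lemma}

\begin{proof}
Fix $I$ and the intervals, and let $y_j=X_{n_j}$. Consider the joint density of the sceneries and of $(y_j,x_j)_{j\in I}$, with respect to $P^J$ and counting measure. It equals $\prod_jW_{m_j-n_j}(y_j,x_j)$, with the $j$th factor evaluated on $\omega^j$, times the transition probabilities across the gaps between the intervals. The latter sum to $1$ over $(y_j)$. Hence
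\[
\E\Bigl[\Phi_x\Big/\prod_jW_{m_j-n_j}(y_j,x_j)\Bigr]\le\sum_{x\in B(N)^I}\E_{P^J}\Phi_x\le\E\bigl|[X]\cap B(N)\bigr|^J\le e^{CJ\lambda},
\]
by the exponential tail of the occupation time. Apply Jensen's inequality given $X$, then Markov's inequality, and then a union bound over the at most $(N+2)^{2J}$ choices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} for superpolynomial growth]
Given $X$, say that $\gamma$ has {\bf class} $n$ if $n$ is the least integer with $[\gamma]\cap[X]\cap\Lambda\subset X[0,n]$. Such a path visits $X_n$. Let $g^{(n)}$ be the contribution of class $n$ to $g_\Lambda$, so that
\begin{equation}\label{eq:class}
g_\Lambda=\sum_{n\ge0}g^{(n)},\qquad g^{(n)}\le e^{b(n+1)}\ \text{in conditional mean given $X$.}
\end{equation}

Suppose that $X$ avoids the rare events of the four lemmas above, and let $\ell/4<\kappa(0,n)\le\ell/2$. Then $n<\min(N,\tau_J)$. Put $D=(X[0,n]\cap\Lambda)\setminus Z$. Each vertex of $D$ is visited up to time $n$ in just one piece, which we call its piece. Vertices of $D$ in different pieces are more than $R$ apart.

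Subdivide class $n$ as follows. Let $I$ be the set of pieces in which $\gamma$ meets $D$. For $j\in I$, let $m_j$ be the last time $m\le n$ in piece $j$ with $X_m\in D\cap[\gamma]$. Fix one subclass, and let $g'$ be its contribution. Then
\[
g'\le e^{b|Z|}Y,\qquad Y=\int_{\rm subclass}r_t\bigl(([\gamma]\cap\Lambda)\setminus Z\bigr)\,d\Psi(\gamma),
\]
and the only trail vertices on which $Y$ depends lie in $D$.

Attach a schedule to each $\gamma$. Its initial colour is the piece of the first vertex of $D$ that $\gamma$ visits, or $1$ if there is none. It switches to colour $j$ whenever $\gamma$ visits a vertex of $D$ in piece $j$ while the current colour is different. Let $\beta(\gamma)$ be its weight. All spacings exceed $R$, and at each switch $\gamma$ is in $X[0,N]$. By the Markov property and \eqref{eq:occ},
\begin{equation}\label{eq:beta}
\int\beta^{2/\theta}d\Psi\le\sum_{i\ge0}\Bigl(\sum_{u>R}(Ju^2)^{2/\theta}\,C\lambda u^3p_u^*\Bigr)^i\le2 .
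\end{equation}
The last inequality holds for large $k$, because $J\le\lambda\le u^8$ and $p_u^*$ decays faster than every power of $u$.

Apply Lemma \ref{lem:comp} to $Y$ with this $\beta$, splitting so that the label of $v\notin D$ is read from $\omega^{j(v)}$. If $v\in D\cap[\gamma]$ has piece $j$, then $j(v)=j$ and $v\in X[\tau_{j-1},m_j]$. So the split variable $\tilde Y$ can be realized on the sceneries of Lemma \ref{lem:np}, with $n_j=\tau_{j-1}$. There it satisfies $\tilde Y\le2Je^{b|Z|}\Phi_x$. By Lemmas \ref{lem:np} and \ref{lem:crowd} and by \eqref{eq:piece},
\[
\E_{t_1,D}\log\tilde Y\le JK+CJ\lambda=o(\ell).
\]
Every path in the subclass visits $X_n$. By Cauchy--Schwarz, \eqref{eq:beta} and \eqref{eq:mono},
\[
\int_{\rm subclass}\beta^{1/\theta}d\Psi\le(2\Gamma(X_n))^{1/2}\le e^{-\ell/8+o(\ell)} .
\]
Therefore $\E[(g')^s\mid X]\le e^{-s\theta\ell/8+o(\ell)}$.

The number of choices of $n$ and of a subclass is at most $(N+2)^{J+1}=e^{o(\ell)}$. Since $x\mapsto x^s$ is subadditive,
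\[
\E\Bigl[\Bigl(\sum_{n:\ \ell/4<\kappa(0,n)\le\ell/2}g^{(n)}\Bigr)^s\Bigm|X\Bigr]\le e^{-c\ell}.
\]

Choose $k_0$ so that the rare events with $k\ge k_0$ have total probability less than $\eps$. The values of $n$ not covered by these scales are bounded in terms of $k_0$, and \eqref{eq:class} applies to them. Hence, with probability at least $1-\eps$, the quantity $\E[g_\Lambda^s\mid X]$ is bounded by a constant that does not depend on $\Lambda$. So $(g_\Lambda)$ is tight.
\end{proof}

\section{Groups of polynomial growth}\label{sec:poly}

Now let $G$ be virtually nilpotent, so that $V(R)\asymp R^d$. Random walks on $G$ have zero entropy. By \cite{KL}, either the speed is zero, or there is a homomorphism $\eta:G\to\Z$ with $\E\eta(X_1)>0$. We show that probes exist at every level if the speed is zero or $d\le3$. This proves Theorem \ref{thm:poly}, and makes Proposition \ref{prop:key} vacuous in these cases. We then prove Proposition \ref{prop:key} in the remaining case.

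\subsection{Walks with zero speed}
Let $M$ be the monoid generated by the steps, and let $G_0$ be a normal nilpotent subgroup of finite index. The walk observed on $G_0$ has zero speed, and its steps generate $G_0$ as a group. Its image in the abelianization is thus centred, so $M\cap G_0$ maps onto the abelianization. A submonoid of a finitely generated nilpotent group with this property is the whole group \cite{Sh}. Hence $M=G$.

It follows that the walk can cross any distance $R$ in at most $CR$ steps, with probability at least $e^{-CR}$. Transience forces $d\ge3$, so $\Gamma$ tends to $0$ at infinity by \eqref{eq:nash}.

\begin{lemma}\label{lem:fill}
There are $\delta>0$ and $C$ such that, for every $\eps\in(0,1)$ and all large $R$, the first $CV(R)$ steps visit a fraction $\delta$ of $B(2R)$ with probability at least $e^{-C\eps V(R)}$.
\end{lemma}

\begin{proof}
Let $m=\lfloor R/\eps\rfloor$. With probability at least $1/2$, the set $X[0,m]$ lies in $B(R)$ and has at least $\rho m/2$ points. Suppose that a set $S$ of at most $V(R)/4$ points has been collected. For uniform $z\in B(R)$, the expected fraction of $zX[0,m]$ lying in $S$ is at most $1/4$. So for some $z$, with probability at least $1/4$, the set $zX[0,m]$ lies in $B(2R)$ and has at least $\rho m/4$ points outside $S$. Steer the walk to $z$ and collect the next $m$ steps. Repeat this $\lfloor V(R)/(4m+4)\rfloor$ times. Each round succeeds with probability at least $e^{-CR}$.
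\end{proof}

Fix $t$. By repeated trials, there is $L$ with $\log L\le C\eps V(R)$ such that, with probability at least $1/2$, the set $X[0,L]$ covers a fraction $\delta$ of a ball $B(z,2R)$ with $z\in B(L)$. Let $A$ be the covered part of one such ball, or $\emptyset$ if there is none. Take $\sigma=L$ and
\[
\phi_x=\frac1{2V(L)}\Bigl(1+\frac1{V(L)}\sum_{z\in B(L)}r_{\delta t}(B(z,2R))\Bigr),\qquad x\in B(L),
\]
with $\phi_x=0$ otherwise. Then
\[
\E\bigl[\E_{t,A}\log\phi_{X_\sigma}\bigr]\ge\tfrac12V(2R)H(\nu_{\delta t}|\mu)-C\eps V(R).
\]
On the other hand, $\E|A\cap X[L,\infty)|=o(V(R))$, because $|A|\le V(2R)$ and $\Gamma$ vanishes at infinity. For small $\eps$ and large $R$ we have a probe.

\subsection{Walks with a drift: a moment bound}
Assume that $\E\eta(X_1)>0$, and call $\eta$ the {\bf height}. The expected time spent at any one height is bounded. Put
\[
\Gamma^*(u)=\sup_{\eta(x)\ge u}\Gamma(x),\qquad\zeta=\liminf_{u\to\infty}\frac{-\log\Gamma^*(u)}{\log u}\in[0,\infty).
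\]

\begin{lemma}\label{lem:U}
For arbitrarily large $n$ there is a set $U$ with $|U|\le n^{1+\zeta+o(1)}$ and $\max_{i\le n}\prob(X_i\notin U)=o(1)$.
\end{lemma}

\begin{proof}
Take $u$ along the liminf, $K=\lceil\log^2u\rceil$ and $n=\lfloor u/(CK)\rfloor$, where $C$ is so large that height $u$ cannot be reached in $Kn$ steps. Let $\Gamma_j=\sum_{i\ge jn}p_i$ and $\pi_j=\sup\Gamma_j$. These numbers decrease from $\pi_0\le C$ to $\pi_K\ge u^{-\zeta-o(1)}$. So there are $j<K$ and $y$ with $\Gamma_{j+1}(y)\ge(1-o(1))\pi_j$.

For $i\le n$ we have $\E\Gamma_j(X_i^{-1}y)\ge\Gamma_{j+1}(y)$. Hence the set
\[
U=\{z\in B(n):\Gamma_j(z^{-1}y)\ge\pi_j/2\}
\]
contains $X_i$ with probability $1-o(1)$. The points $z^{-1}y$ occupy at most $Cn$ heights, so $|U|\le Cn/\pi_j$.
\end{proof}

\begin{lemma}\label{lem:mom}
Suppose that there is no probe at level $t'$, and let $t_1<t'$. Then there is $q>\min(2,1+1/\zeta)$ such that, at level $t_1$,
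\begin{equation}\label{eq:mom}
\|g_m\|_{L^q(P)}\le Cm^C\qquad(m\ge1).
\end{equation}
\end{lemma}

\begin{proof}
We first work at level $t'$. The drift makes $\E|X[0,n]\cap X[n,\infty)|$ bounded. The data $\sigma=n$, $A=X[0,n]$ and $\phi_x=g_n/V(n)$ for $x\in B(n)$ do not form a probe. Thus
\begin{equation}\label{eq:KL}
H(Q^{(n)}_{t'}|P)\le C\log n\qquad(n\ge2).
\end{equation}

Fix $z>1+\zeta$, $m$ and $y$. Let $\mathcal E=\{g_m>y\}$ and $\alpha=Q^{(m)}_{t'}(\mathcal E)$. Put $w=2\max_{B(m)}|\eta|$. Choose $m'=Cm$ so that, whatever the first $m$ steps are, $\eta(X_{m'})>w$ with conditional probability at least $1/2$. We claim that
\begin{equation}\label{eq:tail}
V(m')P(\mathcal E)\ge(\alpha/2)^z .
\end{equation}

Suppose not. A {\it chain} is a sequence $x_1,\dots,x_j$ with $x_{i+1}\in B(x_i,m')$ and $\eta(x_{i+1})>\eta(x_i)+w$, such that $\mathcal E$ occurs as seen from every $x_i$. The balls $B(x_i,m)$ are disjoint, so a chain starts at $e$ with $P$-probability at most $(\alpha/2)^{zj}$. If $X[0,jm']$ is planted, the probability is at least $(\alpha/2)^j$, since $\mathcal E$ is increasing.

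Take $n$ and $U$ from Lemma \ref{lem:U}, and let $j=O(\log n)$ be maximal with $(\alpha/2)^j\ge n^{\eps-1}$. Let $\mathcal F$ be the event that chains start at $M$ points of $U$ whose heights differ pairwise by more than $\log^{3/2}n$. For small $\eps$ and large $n$,
\[
P(\mathcal F)\le\bigl(C|U|n^{-z(1-\eps)}\bigr)^M\le n^{-\eps M}.
\]

With probability tending to $1$, the walk makes $n^{1-o(1)}$ successive visits to $U$ before time $n-\log^2n$, at least $\log^2n$ steps apart, and their heights differ by at least $c\log^2n$. Chains from these points look at disjoint regions, so we may couple the trials with ones run in independent sceneries. The visits occur at stopping times, so these trials are independent, each with success probability at least $n^{\eps-1}$. Hence $Q_{t'}^{(n)}(\mathcal F)\to1$, and the relative entropy in \eqref{eq:KL} is at least $\frac12\eps M\log n-1$. For large $M$ this is a contradiction, which proves \eqref{eq:tail}.

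Since $P(\mathcal E)\le\alpha/y$, we get $Q^{(m)}_{t'}(g_m>y)\le(Cm^C/y)^{1/(z-1)}$. This gives \eqref{eq:mom} at level $t'$ for every $q<1+1/\zeta$. The variable $g_m$ at level $t_1$ is obtained from the one at level $t'$ by averaging over a resampling of each label with probability $1-t_1/t'$. By hypercontractivity \cite{Gr,DS}, this operator maps $L^q(P)$ to $L^{q'}(P)$ with norm $1$, where $q'-1=(q-1)(t'/t_1)^c$. The lemma follows.
\end{proof}

Suppose that $d\le3$. Then $G$ is virtually $\Z^d$. With probability bounded below, the walk visits order $u$ vertices of a fixed tube of volume $O(u^2)$ between the heights $u$ and $2u$. By Cauchy--Schwarz, $\sum_{\eta(x)>0}\Gamma(x)^2=\infty$, and in particular $\zeta\le1$.

Let $\chi=t_1^2\E_\mu\xi^2$, and let $X'$ be an independent copy of $X$. Counting $j$-tuples of common vertices in order of height gives, at level $t_1$,
\[
\E_Pg_{jm}^2=\E(1+\chi)^{|X[0,jm]\cap X'[0,jm]|}\ge\Bigl(\chi\sum_{\eta(x)>0}\prob(x\in X[0,m])^2\Bigr)^j .
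\]
For large $m$ this grows exponentially in $j$, which is incompatible with \eqref{eq:mom}. So probes exist at every level, and Theorem \ref{thm:poly} is proved.

\subsection{Walks with a drift in dimension at least four}
Now let $d\ge4$. Then $p_n^*\le n^{-2+o(1)}$ by \eqref{eq:nash}. Up to a superpolynomially small error, only $u^{1/2+o(1)}$ times contribute to $\Gamma(x)$ when $\eta(x)=u$. So $\zeta\ge3/2$.

Fix $t<t_1<t'$, and assume that there is no probe at level $t'$. Take $q$ from Lemma \ref{lem:mom}, and fix $w$ with $1/\zeta<w<\min(1,q-1)$. Take $a,s,\theta$ from Lemma \ref{lem:comp} for the levels $t<t_1$.

Cut $X$ into {\bf blocks} at the times $n\ge1$ for which $\eta(X_i)<\eta(X_n)\le\eta(X_j)$ whenever $i<n\le j$. Distinct blocks occupy disjoint intervals of heights. After a cut, the increments are independent of the past and have the law of the walk conditioned never to go below its starting height. The durations of the blocks have exponential tails. Indeed, each new height record is a cut with a fixed probability, and a failed attempt takes a time with an exponential tail.

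Given $X$, let $D=[X]\cap\Lambda$. The {\bf contacts} of a path $\gamma$ are the vertices of $[\gamma]\cap D$; let $k\ge1$ be their number. Between two consecutive blocks $i<i'$ that contain contacts there is a {\bf gap} of length $i'-i$. It is {\bf clean} if $\gamma$ never visits a contact below the gap after visiting one above it. Let $k'$ be the total length of the gaps that are not clean.

\begin{claim}\label{cl:back}
For small $\eps>0$, we have $\int e^{\eps(k+k')/\theta-k}\,d\Psi\le1$, uniformly in $X$ and $\Lambda$.
\end{claim}

\begin{proof}
Let $z_1,\dots,z_k$ be the contacts in order of first visit. Let $\delta_i$ be the greatest depth below $\eta(z_i)$ that $\gamma$ reaches between its first visits to $z_i$ and $z_{i+1}$, or at any later time if $i=k$. When $\gamma$ first returns from a contact above a gap to a contact below it, the preceding new contact lies above the gap. Hence $k'\le\sum_i\delta_i$. Given the past at the first visit to $z_i$, the variable $\delta_i$ has a uniform exponential tail. So for small $\eps$, the partial products of $e^{\eps(1+\delta_i)/\theta-1}$ form a supermartingale.
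\end{proof}

Given an integer $R$, cut at the clean gaps longer than $R$. Let $u_1,\dots,u_J$ be their lengths. This leaves {\bf clusters}, which are intervals of $L_0,\dots,L_J$ blocks. They satisfy $\sum_iL_i\le Rk+k'$.

\begin{claim}\label{cl:scale}
For all $A,\eps>0$ there is $C$ such that, for every $\gamma$, some choice of $R$ gives
\[
\prod_{i=0}^J(2L_i)^A\le Ce^{\eps(k+k')}\prod_{i=1}^Ju_i^\eps .
\]
\end{claim}

\begin{proof}
Let $\delta=\min(1,\eps/3A)$ and $R_0=\lceil2/\delta\rceil$. For $R\ge R_0$, the inequality $\log x\le x$ with $x=\delta L_i/R$ gives
\[
\sum_i\log2L_i\le2(J+1)\log R+\delta(k+k').
\]
Write $J=J(R)$, and note that $J(R)\le k$. It suffices to find $R\ge R_0$, bounded in terms of $\delta$, with
\[
J(R)\log R\le\delta\Bigl(k+\sum_i\log u_i\Bigr).
\]
If $R_0$ does not work, then $\sum_i\log u_i\le\delta^{-1}k\log R_0$ for the gaps cut at $R_0$. This sum is at least $\sum_{R\ge R_0}J(R)/R$. Since $\sum1/(R\log R)$ diverges, some $R$ bounded in terms of $\delta$ has $J(R)\log R\le\delta k$.
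\end{proof}

Consider $L$ consecutive blocks, with vertex set $S$. Let $\mathcal H$ be the set of vertices whose height lies between the extreme heights of $S$. Let $Y_S$ be the sum of $r_a([\gamma]\cap\Lambda\cap\mathcal H)$ over all finite paths $\gamma$ that start and end in $S$, weighted by their probabilities.

\begin{claim}\label{cl:cluster}
With the trail planted at level $t_1$, and conditionally on the earlier blocks and their slabs of labels, $\E Y_S^w\le CL^C$.
\end{claim}

\begin{proof}
Translate so that the first of the $L$ blocks starts at $e$, and let $T$ be their total duration. The trail meets $\mathcal H$ only in $S$. Because of the drift, the paths longer than $C_2T$ contribute at most $Te^{bT}\sum_{m>C_2T}e^{-cm}\le1$ in mean, if $C_2$ is large.

The other paths contribute at most $M_T$, obtained by summing over all starting points in $B(T)$, all lengths up to $C_2T$, and all intervals of heights in $[-CT,CT]$. Dropping factors and lowering the level both decrease $L^q(P)$ norms. So $\|M_T\|_{L^q(P)}\le CT^C$ by \eqref{eq:mom}. The law of the walk after a cut has a bounded density with respect to $\Psi$. Hence, with only $S$ planted,
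\[
\E[M_n^{q-1};T=n]\le C\,\E_P[g_nM_n^{q-1}]\le Cn^C .
\]
Now use H\"older's inequality, $w<q-1$ and $\prob(T=n)\le C^Le^{-cn}$, and sum over $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} in the remaining case]
Choose $\eps$ as in Claim \ref{cl:back}, and also so small that $\sum_uu^\eps\Gamma^*(u)^w<\infty$. Fix a large $A$, and cut each $\gamma$ as in Claim \ref{cl:scale}. Since the cuts are clean, $\gamma$ visits its clusters in order. Its $i$th segment runs from its first to its last visit to a contact in cluster $i$.

Apply Lemma \ref{lem:comp} to $g_\Lambda$, with $\beta=e^{\eps(k+k')}$. In the splitting, keep only the factors at vertices that lie both on a segment and in the slab $\mathcal H$ of that segment's cluster. All contacts are kept. By Claim \ref{cl:back},
\[
\tfrac1s\log\E_{t,D}g_\Lambda^s\le(1-\theta)\,\E_{t_1,D}\log\tilde Y .
\]

The paths with given $(L_i)$ and $(u_i)$ contribute to $\tilde Y$ at most
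\[
C\prod_{i=0}^J(2L_i)^{-A}Y_{S_i}\prod_{i=1}^Ju_i^\eps\,\Gamma^*(u_i),
\]
where $S_i$ is the vertex set of cluster $i$. The slabs of the clusters are disjoint. By subadditivity of $x\mapsto x^w$ and Claim \ref{cl:cluster},
\[
\E\tilde Y^w\le C\sum_{J\ge0}\Bigl(\sum_L(2L)^{-Aw}CL^C\Bigr)^{J+1}\Bigl(\sum_uu^\eps\Gamma^*(u)^w\Bigr)^J .
\]
For large $A$ this is finite, and it does not depend on $\Lambda$. So $(g_\Lambda)$ is tight under $Q_t$. This completes the proof of Proposition \ref{prop:key}, and of Theorem \ref{thm:main}.
\end{proof}

\section{Finding the entropy threshold}\label{sec:ent}

\begin{proof}[Proof of Part (1) of Theorem \ref{thm:ent}]
Here $h>0$, so $G$ is not virtually nilpotent. Almost surely $-\frac1n\log p_n(X_n)\to h$ \cite{KV}. With \eqref{eq:green} and Borel--Cantelli, this gives $\Gamma(X_n)\le e^{-hn+o(n)}$, a known bound (see \cite{BHM}).

Use the decomposition \eqref{eq:class} at level $1$, and choose $u$ with $\rho H(\nu|\mu)<u<h$. The term $g^{(n)}$ does not depend on the labels of $[X]\setminus X[0,n]$, and its $P$-mean is at most $\Gamma(X_n)$. A change of measure gives
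\[
\E[\min(g^{(n)},1)\mid X]\le\prob\bigl(r_1(X[0,n])>e^{un}\mid X\bigr)+e^{un}\Gamma(X_n).
\]
Since $|X[0,n]|/n\to\rho$, both terms almost surely decay exponentially, and neither depends on $\Lambda$. Hence $(g_\Lambda)$ is tight, and \cite[Proposition 1.1]{BP} finishes the proof.
\end{proof}

\begin{proof}[Proof of Part (2) of Theorem \ref{thm:ent}]
Let $\Omega=\{0,1\}$, $\nu(1)=\alpha$ and $\mu(1)=\alpha e^{-u/\alpha}$. Then $H(\nu|\mu)\le u$. Choose $\eps$ with $h+2\eps<(1-\eps)\rho u$, and $L$ with $H(X_L)\le(h+\eps)L$.

Let $n$ be a large multiple of $L$. With probability tending to $1$, the sequence $X_0,X_L,\dots,X_n$ belongs to a fixed list of at most $e^{(h+2\eps)n}$ sequences. The $L$-neighbourhood of each has at most $C_Ln$ vertices. Under $Q_1$, with probability tending to $1$, one of these neighbourhoods contains $m=\lceil(1-\eps)\alpha\rho n\rceil$ ones. Under $P$, this has probability at most
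\[
e^{(h+2\eps)n}\binom{C_Ln}{m}\mu(1)^m\le e^{(h+2\eps)n}\bigl(C'e^{-u/\alpha}\bigr)^m ,
\]
where $C'$ does not depend on $\alpha$. For small $\alpha$ the right side tends to $0$, so $P$ and $Q_1$ are singular.
\end{proof}

\end{document}
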